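# Positive Curvature and the Ricci Tensor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide, in every dimension $n\ge4$, whether a closed Riemannian manifold of positive curvature is determined by its Ricci tensor. In dimension four a metric with positive curvature operator is determined up to scale, among all metrics. For every $n\ge5$ there are two nonproportional metrics on $S^n$ with positive curvature operator and the same Ricci tensor. For positive sectional curvature such pairs exist for every $n\ge4$. Uniqueness comes from the index of a twisted Dirac operator, and nonuniqueness from the spectral flow of a family of Hessians.

&nbsp;

A metric and its Ricci tensor are sections of the same bundle, so one may hope to recover the first from the second, up to a constant factor. This is the uniqueness half of the prescribed Ricci curvature problem [B, Chapter 5], [BP]. Hamilton [H1] proved uniqueness for the round sphere. DeTurck and Koiso [DK] proved that the Ricci tensor determines the Levi-Civita connection of any closed Einstein manifold with nonnegative sectional curvature. Their method imposes a curvature condition on the Ricci tensor, regarded as a metric in its own right; see also [S]. Uniqueness is also known within a conformal class [X], and locally near certain Einstein metrics [D2]. It fails for products, for Kähler metrics in different Kähler classes, and for some homogeneous metrics. Lauret and Will [LW] give examples of the last kind and ask which metrics are determined by their Ricci tensors. As far as we know, it has remained open whether positive curvature alone is enough, that is, whether the Einstein hypothesis in [DK] can be dropped.

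In this paper we answer that question for $n\ge4$. A metric with positive curvature operator on a closed connected four-manifold is determined up to scale by its Ricci tensor (Theorem 1.4). Our main result, Theorem 3.10, shows that neither hypothesis can be relaxed. It produces a metric $g$ on $S^n$ which is not invariant under the antipodal map $\tau$, although its Ricci tensor is. The metric has positive sectional curvature if $n=4$ and positive curvature operator if $n\ge5$. Thus $g$ and $\tau^*g$ have the same Ricci tensor and different Levi-Civita connections. They are isometric, by $\tau$, and we do not construct nonisometric pairs. Nor do we settle the case $n=3$.

The four dimensional case is treated in §1. We couple the Dirac operator of one metric to the spinor bundle of the other, as in the scalar curvature comparison theorems of Llarull [Ll], Goette and Semmelmann [GS], and Listing [Li]. The curvature term is bounded by the Ricci tensor whenever the curvature tensor is a sum of squares of decomposable 2-forms. In dimension four every positive curvature operator is such a sum.

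The counterexamples begin with a linear problem in flat space, solved in §2. There we construct a field of positive curvature tensors for which a certain quadratic functional of vector fields takes a negative value. In §3 we identify this functional as the leading part of a Hessian, that of an action whose critical points have prescribed Ricci tensor. Inserting two small copies of the flat model into the round sphere gives a path of positively curved metrics along which the Hessian has nonzero spectral flow. The proof of the main theorem, in §4, turns the spectral flow into a bifurcation which breaks the antipodal symmetry.

**Contents**

- §1. The four dimensional case
- §2. A flat model
- §3. The Hessian family
- §4. Proof of the main theorem

## §1 The four dimensional case

### §1.1. Curvature cones

A *curvature tensor* on a vector space is a 4-tensor with the symmetries of the Riemann tensor, including the first Bianchi identity. Our signs make $R(U,V,U,V)$ positive on the round sphere, and $\operatorname{Ric}_{ik}=h^{jl}R_{ijkl}$. We identify $R$ with the quadratic form

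$$R(p)=\sum_{i<j,\;k<l}R_{ijkl}\,p^{ij}p^{kl}\tag{1.1}$$

on bivectors. The Bianchi identity says that the 4-form obtained by replacing each $p^{ij}p^{kl}$ with $dz^i\wedge dz^j\wedge dz^k\wedge dz^l$ vanishes.

Let $\mathcal C_{\rm op}$ be the set of curvature tensors for which (1.1) is positive definite. Let $\mathcal C_{\rm sec}$ be the set for which it is positive on nonzero decomposable bivectors. Both are open convex cones, stable under the addition of semidefinite curvature tensors. Neither depends on a choice of inner product.

The following condition is due to Petrunin [P].

**Definition 1.2.** A curvature tensor has *positive cosectional curvature* if it lies in the interior of the convex cone generated by the tensors $\omega\otimes\omega$, where $\omega$ runs over decomposable 2-forms.

Such a tensor lies in $\mathcal C_{\rm op}$. In dimension four the converse is known to hold, and we include the short proof.

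**Lemma 1.3.** *If $n=4$, every element of $\mathcal C_{\rm op}$ has positive cosectional curvature.*

*Proof.* Write $R=\sum_{\alpha=1}^6\omega_\alpha\otimes\omega_\alpha$. By the Bianchi identity the symmetric matrix $(\omega_\alpha\wedge\omega_\beta)$ has trace zero. An orthogonal change of the $\omega_\alpha$, which does not alter $R$, therefore makes its diagonal vanish. Then every $\omega_\alpha$ is decomposable. Since $\mathcal C_{\rm op}$ is open, it lies in the interior of the cone. ∎

### §1.2. The Dirac operator of two metrics

**Theorem 1.4.** *Let $(M,h)$ be a closed connected manifold of even dimension $n\ge4$ with positive cosectional curvature. If a metric $g$ on $M$ satisfies $\operatorname{tr}_g(\operatorname{Ric}_g-\operatorname{Ric}_h)\ge0$, then $g$ is a constant multiple of $h$. In particular, if $n=4$ and $h$ has positive curvature operator, then $\operatorname{Ric}_g=\operatorname{Ric}_h$ only when $g$ is a constant multiple of $h$.*

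*Proof.* The universal cover of $M$ is diffeomorphic to a sphere [H2], [BW], so we may assume $M=S^n$. Let $S_g,S_h$ be the spinor bundles of the two metrics, and let $D$ be the Dirac operator of $g$ coupled to $S_h$. For $g=h$ this is $d+d^*$. Hence for every $g$ its index, for the product grading, is $\pm\chi(M)\ne0$. Choose $\Psi\ne0$ with $D\Psi=0$.

At a given point write $R_h=\sum\omega_\alpha\otimes\omega_\alpha$ with $\omega_\alpha$ decomposable. The Lichnerowicz formula [LM, II.8.17] reads

$$D^2=\nabla^*\nabla+\tfrac14\operatorname{scal}_g+W,\qquad W=\pm\tfrac12\sum_\alpha c_g(\omega_\alpha)\otimes c_h(\omega_\alpha),\tag{1.5}$$

where $c$ denotes Clifford multiplication. The sign plays no role.

For decomposable $\omega$ the operator $c(\omega)$ has norm $|\omega|$. Write $\omega=\lambda\,e^1\wedge e^2$ with $e^1,e^2$ orthonormal for $h$. Then $\omega\otimes\omega$ contributes $\lambda^2(e^1\otimes e^1+e^2\otimes e^2)$ to $\operatorname{Ric}_h$, and

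$$|\omega|_g\,|\omega|_h\le\lambda^2|e^1|_g|e^2|_g\le\tfrac12\lambda^2\bigl(|e^1|_g^2+|e^2|_g^2\bigr).$$

Summing over $\alpha$ gives

$$\|W\|\le\tfrac14\operatorname{tr}_g\operatorname{Ric}_h\le\tfrac14\operatorname{scal}_g.\tag{1.6}$$

The first inequality is strict wherever $g$ is not proportional to $h$. Indeed, at such a point there are $h$-orthonormal covectors $e^1,e^2$ of different $g$-lengths. By Definition 1.2 we may include a small multiple of $e^1\wedge e^2$ among the $\omega_\alpha$.

Integrating (1.5) against $\Psi$ shows that $\Psi$ is parallel, so nowhere zero, and that equality holds in (1.6) everywhere. Therefore $g=e^{2u}h$ for a function $u$. Now

$$0\le\operatorname{tr}_h(\operatorname{Ric}_g-\operatorname{Ric}_h)=-2(n-1)\operatorname{div}\operatorname{grad}u-(n-1)(n-2)|du|^2,$$

and integration gives $du=0$. The last assertion follows from Lemma 1.3. ∎

## §2 A flat model

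For the rest of the paper either $\mathcal C=\mathcal C_{\rm op}$ and $n\ge5$, or $\mathcal C=\mathcal C_{\rm sec}$ and $n\ge4$.

### §2.1. Linearized curvature

For a symmetric tensor field $\kappa$ on $\mathbb R^n$ define the field of curvature tensors

$$\dot R(\kappa)_{ijkl}=\tfrac12\bigl(\partial_j\partial_k\kappa_{il}+\partial_i\partial_l\kappa_{jk}-\partial_i\partial_k\kappa_{jl}-\partial_j\partial_l\kappa_{ik}\bigr).\tag{2.1}$$

In coordinates, the curvature of a metric $h$ is $\dot R(h)$ plus an expression quadratic in the Christoffel symbols. If $E$ is a constant curvature tensor, then $\kappa_{ik}=-\frac13E_{ijkl}z^jz^l$ satisfies $\dot R(\kappa)=E$.

We will use logarithmic cutoffs. For every $\rho>0$ there is a smooth function $\theta_\rho$ on Euclidean space with values in $[0,1]$, equal to $1$ near the origin and supported in $|x|\le\rho$, such that

$$|x|\,|\partial\theta_\rho|+|x|^2\,|\partial^2\theta_\rho|\le\rho.\tag{2.2}$$

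For example, apply a fixed smooth step function to $L^{-1}\log(\rho/|x|)$ with $L$ large. The use of such cutoffs to change a 2-jet along a submanifold is familiar from Gromov's local flexibility lemma [BH].

Given a field $R$ of curvature tensors, a vector field $\xi$, and constant vectors $e_1,\dots,e_r$, set

$$Q=\sum_{j,k=1}^r\Bigl[R(\partial_{e_k}\xi,\,e_j,\,\partial_{e_k}\xi,\,e_j)-R(\partial_{e_k}\xi,\,\partial_{e_j}\xi,\,e_k,\,e_j)\Bigr].\tag{2.3}$$

**Proposition 2.4.** *There exist a constant tensor $R_0\in\mathcal C$, compactly supported smooth fields $\kappa$ and $\xi$ on $\mathbb R^n$, and a basis $e_1,\dots,e_n$, such that $R=R_0+\dot R(\kappa)$ takes values in $\mathcal C$ and $\int_{\mathbb R^n}Q<0$.*

The proof occupies the remainder of this section.

### §2.2. Prescribing curvature along a subspace

Split $\mathbb R^n=X\oplus Y$, with coordinates $x_a,y_i$ and coordinate vectors $X_a,Y_i$. Call a curvature tensor $E$ *mixed* if, up to its symmetries, its only nonzero components are the $E(X_a,Y_i,X_b,Y_j)$. By the Bianchi identity these components are then symmetric in $a,b$ and in $i,j$.

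**Lemma 2.5.** *Let $A\in\mathcal C_{\rm op}$, and let $Z$ be a compactly supported smooth field of curvature tensors on $Y$ with $A+Z(y)\in\mathcal C$ for all $y$. Suppose there is a symmetric tensor field $\kappa_1$, linear in $x$ and compactly supported in $y$, such that $\dot R(\kappa_1)(0,y)-Z(y)$ is mixed for all $y$. Let $\Omega\subset Y$ be compact.*

*Then there are $R_0\in\mathcal C$ and a compactly supported $\kappa$ such that $R=R_0+\dot R(\kappa)$ takes values in $\mathcal C$, and $R(0,y)=A+Z(y)$ for $y\in\Omega$, except in the components with four $X$-indices.*

*Proof.* Let $P=\sum(p^{x_ay_i})^2$ and $P'=\sum_{a<b}(p^{x_ax_b})^2$. Let $\theta(x)$ be a cutoff equal to $1$ near the origin. The components of $\dot R(\theta\kappa_1)$ with four $Y$-indices involve only $y$-derivatives, so they are $O(|x|)$. If the support of $\theta$ is small, then $A+\dot R(\theta\kappa_1)$ is everywhere positive definite on $\Lambda^2Y$. The null space of $P+P'$ is $\Lambda^2Y$. By compactness, for a large constant $\lambda$ the tensors

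$$R_0=A+\lambda(P+P'),\qquad R_1=R_0+\dot R(\theta\kappa_1)$$

are positive definite everywhere.

Choose a compactly supported function $\psi_1:Y\to[0,1]$ equal to $1$ on $\Omega$. The field

$$E(y)=Z(y)-\dot R(\kappa_1)(0,y)-\lambda\psi_1(y)P$$

is mixed and compactly supported, and

$$R_1(0,y)+E(y)=A+Z(y)+\lambda(1-\psi_1)P+\lambda P'\in\mathcal C.$$

Let $\kappa_2(Y_i,Y_j)=-E(y)(x,Y_i,x,Y_j)$, with all other components zero. Then $\dot R(\kappa_2)(0,y)=E(y)$.

Put $\kappa=\theta\kappa_1+\theta_\rho(x)\kappa_2$. For $|x|\ge\rho$ we have $R=R_1$. For $|x|\le\rho$, (2.2) gives

$$R(x,y)=R_1(0,y)+\theta_\rho(x)E(y)+O(\rho).$$

The first two terms form a convex combination of $R_1(0,y)$ and $R_1(0,y)+E(y)$, so they range in a compact subset of $\mathcal C$ independent of $\rho$. Hence $R\in\mathcal C$ for small $\rho$. Finally, $R(0,y)=A+Z(y)+\lambda P'$ for $y\in\Omega$. ∎

### §2.3. The model for positive curvature operator

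*Proof of Proposition 2.4 ($\mathcal C=\mathcal C_{\rm op}$).* Take $\dim Y=3$, so that $\dim X\ge2$. For a large integer $N$ set

$$b_1=\frac{\sin Ny_1}{N},\qquad b_2=\frac{\sin Ny_2}{N},\qquad b_3=\frac{\sin N^2y_3}{N^2},\qquad a_i=\frac{\partial b_i}{\partial y_i}.\tag{2.6}$$

Let $c=1/32$, let $|p|^2$ be the sum of the squares of the coordinates of $p$, and define

$$\begin{aligned}
A(p)&=c|p|^2+(p^{y_1y_3})^2+\tfrac2c\bigl[(p^{x_1x_2})^2+(p^{y_2y_3})^2\bigr],\\
S(p)&=\bigl(a_1p^{x_1y_1}+a_2p^{x_2y_2}+a_3p^{y_1y_3}\bigr)^2-a_3^2(p^{y_1y_3})^2\\
&\qquad+2a_1a_2\,p^{x_1x_2}p^{y_1y_2}+2a_2a_3\,p^{x_2y_1}p^{y_2y_3}.
\end{aligned}\tag{2.7}$$

The last two terms of $S$ cancel the 4-form of the first, so $S$ is a curvature tensor. Since $|a_i|\le1$ and $2|st|\le\frac2cs^2+\frac c2t^2$, we have $A+S\ge\frac c2|p|^2$.

Fix a nonzero function $\chi\in C_c^\infty(Y)$ and a compactly supported cutoff $\psi:Y\to[0,1]$ equal to $1$ on $\Omega=\operatorname{supp}\chi$. Let $\kappa_1$ have, up to symmetry, only the components

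$$\kappa_1(X_2,Y_2)=-2x_1\psi\,b_1a_2,\qquad\kappa_1(Y_1,Y_1)=2x_1\psi\,a_1b_3,\qquad\kappa_1(Y_1,Y_2)=2x_2\psi\,a_2b_3.\tag{2.8}$$

Along $x=0$ the components of $\dot R=\dot R(\kappa_1)$ with zero, three or four $X$-indices vanish. By (2.1), along $x=0$,

$$\begin{aligned}
\dot R(X_1,X_2,Y_k,Y_l)&=\tfrac12\partial_{x_1}\bigl[\partial_{y_l}\kappa_1(X_2,Y_k)-\partial_{y_k}\kappa_1(X_2,Y_l)\bigr],\\
\dot R(X_a,Y_j,Y_k,Y_l)&=\tfrac12\partial_{x_a}\bigl[\partial_{y_l}\kappa_1(Y_j,Y_k)-\partial_{y_k}\kappa_1(Y_j,Y_l)\bigr].
\end{aligned}$$

Modulo $O(1/N)$, the only nonzero components of types $XXYY$ and $XYYY$ are therefore

$$\begin{gathered}
\dot R(X_1,X_2,Y_1,Y_2)=\psi a_1a_2,\qquad\dot R(X_1,Y_1,Y_1,Y_3)=\psi a_1a_3,\\
\dot R(X_2,Y_1,Y_2,Y_3)=\dot R(X_2,Y_2,Y_1,Y_3)=\psi a_2a_3.
\end{gathered}$$

Here the higher frequency of $b_3$ is what makes $b_3\,\partial_{y_2}a_2=O(1/N)$. These are the corresponding components of $\psi S$. So along $x=0$ the tensor $\dot R(\kappa_1)-\psi S$ lies within $O(1/N)$ of the subspace of mixed tensors.

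Let $\Pi$ be a fixed linear projection on curvature tensors whose kernel is that subspace, and put

$$Z=\psi S+\Pi\bigl(\dot R(\kappa_1)|_{x=0}-\psi S\bigr)=\psi S+O(1/N).$$

By convexity $A+\psi S\ge\frac c2|p|^2$, so $A+Z\in\mathcal C$ for large $N$. Lemma 2.5 applies and produces $R_0$ and $\kappa$.

Let $(V_1,V_2,V_3)=(X_1,X_2,Y_1)$ and $\xi_0=\chi\sum b_kV_k$. Then $\partial_{y_k}\xi_0=\chi a_kV_k+O(1/N)$. Denote by $Q_Y$ the sum (2.3) formed with the three vectors $Y_1,Y_2,Y_3$. It does not involve components with four $X$-indices. For the tensor $R'=A+S$ we read off from (2.7) that

$$\sum_jR'(V_k,Y_j,V_k,Y_j)=\begin{cases}a_k^2+3c,&k=1,2,\\1+2c,&k=3,\end{cases}\qquad R'(V_k,V_j,Y_k,Y_j)=a_ka_j\quad(k\ne j).$$

Hence along $x=0$,

$$Q_Y(\xi_0)=\chi^2\Bigl[a_1^4+a_2^4+a_3^2+c(3a_1^2+3a_2^2+2a_3^2)-2\sum_{k<j}a_k^2a_j^2\Bigr]+O(1/N).$$

As $N\to\infty$ the bracket converges weakly to

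$$\tfrac38+\tfrac38+\tfrac12+4c-\tfrac32=-\tfrac18.\tag{2.9}$$

Fix $N$ so large that the integral of $Q_Y(\xi_0)$ over $\{0\}\times Y$ is negative.

By continuity the integral over $\{x\}\times Y$ is negative for small $x$. Put $\xi=\chi_1(x)\xi_0(y)$, where $\chi_1\ne0$ is supported near the origin. Then $\int_{\mathbb R^n}Q_Y(\xi)<0$. Finally, take the basis consisting of the $Y_i$ and the $\delta X_a$. The integral of (2.3) is a polynomial in $\delta$ whose constant term is $\int Q_Y(\xi)$, so it is negative for small $\delta>0$. ∎

### §2.4. The model for positive sectional curvature

*Proof of Proposition 2.4 ($\mathcal C=\mathcal C_{\rm sec}$).* Take $\dim Y=2$ and replace (2.7) with

$$\begin{aligned}
A(p)&=c|p|^2+2(p^{x_1x_2})^2+2(p^{y_1y_2})^2,\\
S(p)&=a_1a_2\bigl(2p^{x_1x_2}p^{y_1y_2}+p^{x_1y_1}p^{x_2y_2}-p^{x_1y_2}p^{x_2y_1}\bigr).
\end{aligned}$$

Again $S$ is a curvature tensor. On decomposable bivectors the Plücker relation gives $S(p)=3a_1a_2\,p^{x_1x_2}p^{y_1y_2}$, so there $A+\psi S\ge c|p|^2$.

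Keep only the first component in (2.8), define $Z$ as before, and take $\xi_0=\chi(b_1X_1+b_2X_2)$. Along $x=0$ we now find

$$Q_Y(\xi_0)=\chi^2\bigl[2c(a_1^2+a_2^2)-2a_1^2a_2^2\bigr]+O(1/N).$$

The bracket converges weakly to $2c-\frac12<0$. The rest of the argument is unchanged. ∎

## §3 The Hessian family

### §3.1. The action and its gauge fixing

For a symmetric tensor $k$ on $S^n$, a metric $g$ and a diffeomorphism $\varphi$, set

$$F_k(g,\varphi)=\int\bigl(\operatorname{tr}_g\varphi^*k-\operatorname{scal}_g\bigr)\,dV_g=F_k(\varphi_*g,\mathrm{id}).\tag{3.1}$$

Write $\bar\gamma=\gamma-\frac12(\operatorname{tr}_g\gamma)g$. This operation is invertible since $n>2$. The derivative of (3.1) with respect to $g$, in the direction $\gamma$, is

$$\int\langle\operatorname{Ric}_g-\varphi^*k,\ \bar\gamma\rangle\,dV_g.\tag{3.2}$$

The variational description of the Ricci equation appears in [H1]. The device of adding a diffeomorphism to the unknowns is DeTurck's; see [D1] and [B, Chapter 5].

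Fix a metric $h$ whose Ricci tensor $k$ is positive definite. Until further notice all operations refer to $h$. For $\zeta=(\gamma,\xi)$, a small symmetric tensor and a small vector field, put

$$g=h+\gamma,\qquad\varphi_\xi(x)=\frac{x+\xi(x)}{|x+\xi(x)|}\quad(x\in S^n\subset\mathbb R^{n+1}).$$

The first order part of $(\varphi_\xi)_*g-h$ is $s(\zeta)=\gamma-L_\xi h$. We use the gauge function

$$w(\zeta)=\operatorname{div}\bar\gamma-2k(\xi,\cdot).\tag{3.3}$$

On infinitesimal diffeomorphisms it is the invertible operator

$$w(L_\eta h,\eta)=-(\nabla^*\nabla+k)\eta.\tag{3.4}$$

By (3.1) and (3.2), $\zeta=0$ is a critical point of $F_k+\frac12\int|w|^2$. The Hessian there is

$$H(\zeta)=\int\bigl\langle\operatorname{Ric}'(s(\zeta)),\,\overline{s(\zeta)}\bigr\rangle+\int|w(\zeta)|^2,\tag{3.5}$$

where $\operatorname{Ric}'$ is the linearization of the Ricci tensor at $h$.

Let $\mathcal V^0$ be the space of pairs $(uh,0)$, with $u$ a function. Let $\mathcal V^1$ be the space of pairs $(\gamma,\xi)$ with $\operatorname{tr}\gamma=0$.

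**Proposition 3.6.**

1. *The spaces $\mathcal V^0$ and $\mathcal V^1$ are $H$-orthogonal, and $H(uh,0)=-\frac{n(n-2)}4\int|du|^2$.*
2. *On $\mathcal V^1$ the form $H$ is that of a second order operator with positive definite principal symbol.*
3. *Let $Q$ be the expression (2.3), formed with the curvature $R$ of $h$, covariant derivatives and an orthonormal frame. Then for a constant $C_n$ depending only on $n$,*
$$\Bigl|H(0,\xi)-2\int Q\Bigr|\le C_n\int|R|^2|\xi|^2.$$
4. *If $h$ is the unit round metric, then $H$ is positive definite on $\mathcal V^1$.*

*Proof.* Let $\beta=\operatorname{div}\bar\gamma$, and let $\Delta_L$ be the Lichnerowicz Laplacian. Recall that $2\operatorname{Ric}'(\gamma)=\Delta_L\gamma+L_{\beta^\sharp}h$ [B, §1.K] and that $\operatorname{Ric}'(L_\xi h)=L_\xi k$. The first term of (3.5), being a Hessian, comes from a symmetric bilinear form. Expanding it we obtain

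$$H=\int\Bigl[\tfrac12\langle\Delta_L\gamma,\bar\gamma\rangle-2\langle L_\xi k,\bar\gamma\rangle-4\langle\beta,k\xi\rangle+\langle L_\xi k,\overline{L_\xi h}\rangle+4|k\xi|^2\Bigr].\tag{3.7}$$

The contracted Bianchi identity gives $\operatorname{tr}L_\xi k=2\operatorname{div}(k\xi)$. So for $\gamma=uh$ the second and third terms cancel after integration. Also $\Delta_L$ preserves trace-free tensors, and $\Delta_L(uh)=(\nabla^*\nabla u)h$. This proves (1).

The fourth term of (3.7) is the integral of

$$2\xi^m\nabla_mk_{ij}\nabla^j\xi^i+2k_{mj}\nabla_i\xi^m(\nabla^i\xi^j+\nabla^j\xi^i)-2\operatorname{div}\xi\,\operatorname{div}(k\xi).$$

Apply the identity $\int\operatorname{div}\xi\operatorname{div}V=\int\nabla_j\xi^i\nabla_iV^j+\int k(\xi,V)$ with $V=k\xi$. The integral becomes

$$2\int k_{mj}\nabla_i\xi^m\nabla^i\xi^j+2\int\xi^m\nabla^j\xi^i\,(\nabla_mk_{ij}-\nabla_ik_{mj})-2\int|k\xi|^2.$$

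By the second Bianchi identity $\nabla_mk_{ij}-\nabla_ik_{mj}=-\nabla^lR_{mijl}$. After integration by parts the middle term equals

$$-2\int R_{milj}\nabla^l\xi^m\nabla^j\xi^i+2\int R_{mijl}\,\xi^m\nabla^l\nabla^j\xi^i.$$

Only the commutator $[\nabla^l,\nabla^j]$ contributes to the last integrand, which is therefore $O(|R|^2|\xi|^2)$. This proves (3).

The terms of (3.7) which couple $\gamma$ to $\xi$ have order one. The second term of (2.3) vanishes when $\nabla\xi$ has rank one. So on $\mathcal V^1$ the principal symbol at a unit covector is $\frac12|\gamma|^2+2k(\xi,\xi)$. This proves (2).

On the round sphere $k=(n-1)h$, the coupling terms cancel, and $\Delta_L=\nabla^*\nabla+2n$ on trace-free tensors. Hence on $\mathcal V^1$

$$H=\tfrac12\int\bigl(|\nabla\gamma|^2+2n|\gamma|^2\bigr)+2(n-1)\int\bigl(|\nabla\xi|^2+(n-1)|\xi|^2\bigr),$$

which proves (4). ∎

### §3.2. A path of metrics; main theorem

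Call a tensor field on $S^n$ *even* or *odd* according as $\tau^*$ acts on it by $+1$ or $-1$. Let $h_0$ be the unit round metric.

**Proposition 3.8.** *There is an even metric $h_1$, arbitrarily $C^1$-close to $h_0$, with the following properties. The metrics $h_t=(1-t)h_0+th_1$ have curvature in $\mathcal C$ for $0\le t\le1$. The Hessian at $h_1$ satisfies $H(0,\xi)<0$ for some odd vector field $\xi$.*

*Proof.* Take $R_0,\kappa,\xi,R$ from Proposition 2.4, and use linear coordinates in which $e_1,\dots,e_n$ is the standard basis. Let $z$ be normal coordinates for $h_0$ at the north pole, and let $R_{\rm rd}$ be the curvature tensor of $h_0$ there. Choose a homogeneous quadratic field $\kappa_0$ with $\dot R(\kappa_0)=R_0-R_{\rm rd}$. Near the north pole set

$$h_1=h_0+\theta_\rho(z)\,\kappa_0(z)+\epsilon^2\kappa(z/\epsilon).$$

Here $\epsilon\le\rho$ is so small that $\theta_\rho=1$ near the supports of $\kappa(z/\epsilon)$ and $\xi(z/\epsilon)$. Make the antipodal modification at the south pole.

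For $|z|\le\rho$ the Christoffel symbols of $h_t$ are $O(\rho)$. By (2.2) the curvature of $h_t$ there is

$$(1-t\theta_\rho)R_{\rm rd}+t\theta_\rho\,R(z/\epsilon)+O(\rho),$$

uniformly in $t$ and $\epsilon$. The first two terms range in a fixed compact subset of $\mathcal C$. Fix $\rho$ so small that the curvature lies in $\mathcal C$. Note also that $h_1-h_0=O(\rho)$ in $C^1$.

Now let $\epsilon\to0$ and put $\xi_\epsilon(z)=\epsilon\,\xi(z/\epsilon)$. On its support $h_1$ is Euclidean up to $O(\epsilon^2)$, its Christoffel symbols are $O(\epsilon)$, and its curvature is $R(z/\epsilon)+O(\epsilon)$. Proposition 3.6(3) gives

$$H(0,\xi_\epsilon)=\epsilon^n\Bigl(2\int_{\mathbb R^n}Q+O(\epsilon)\Bigr),$$

which is negative for small $\epsilon$. The odd field $\xi_\epsilon-\tau^*\xi_\epsilon$ gives twice this value. ∎

Let $k_t,s_t,w_t,H_t$ be the objects of §3.1 attached to $h_t$. To work on a fixed bundle, write

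$$\gamma=uh_t+\bigl(\gamma'-\tfrac1n(\operatorname{tr}_{h_t}\gamma')h_t\bigr),\qquad\operatorname{tr}_{h_0}\gamma'=0,$$

and use $(u,\gamma',\xi)$ as coordinates for $\zeta$. In these coordinates $\mathcal V^0$ and $\mathcal V^1$ do not depend on $t$. Represent $H_t$ by an operator $\mathcal H_t$, using the $L^2$ product of $h_0$ on these triples. Then $\mathcal H_t$ is self-adjoint and elliptic, and it depends analytically on $t$. It preserves $\mathcal V^0$, $\mathcal V^1$ and parity. Its kernel on $\mathcal V^0$ consists of the constants, so its odd kernel lies in $\mathcal V^1$.

Let $\iota(t)$ be the number of negative eigenvalues of $\mathcal H_t$ on $\mathcal V^1_{\rm odd}$. It is finite by Proposition 3.6(2).

**Corollary 3.9.** *There is $t_*\in(0,1)$ such that $\mathcal H_t$ has no odd kernel for $t\ne t_*$ near $t_*$, and $\iota$ takes different values on the two sides of $t_*$.*

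*Proof.* By Proposition 3.6(4) there is no odd kernel at $t=0$, and $\iota(0)=0$. By the analytic Fredholm theorem an odd kernel occurs for only finitely many $t\in[0,1]$. Away from these values $\iota$ is locally constant. Proposition 3.8 gives $\iota(t)>0$ for all $t$ near $1$. ∎

In other words, the odd part of the family has nonzero spectral flow. Its nonlinear consequence is our main theorem.

**Theorem 3.10.** *For every $n\ge4$ there is a smooth metric $g$ on $S^n$ with positive sectional curvature such that*

$$\operatorname{Ric}_g=\operatorname{Ric}_{\tau^*g}\qquad\text{and}\qquad g\ne\tau^*g.$$

*If $n\ge5$, it may be chosen with positive curvature operator. In all cases it may be chosen arbitrarily $C^1$-close to the round metric. The metrics $g$ and $\tau^*g$ are not proportional, and their Levi-Civita connections are different.*

By Theorem 1.4, the restriction $n\ge5$ in the second assertion cannot be weakened to $n\ge4$.

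## §4 Proof of the main theorem

We use the finite dimensional case of a standard bifurcation theorem.

**Theorem 4.1** [FPR]. *Let $f_t(v)$ be a smooth function of $t\in[t_-,t_+]$ and of $v$ near $0\in\mathbb R^d$. Suppose that $0$ is a critical point of every $f_t$, and that the Hessians of $f_{t_-}$ and $f_{t_+}$ at $0$ are nondegenerate with different Morse indices. Then every neighborhood of $0$ contains a nonzero critical point of some $f_t$.*

### §4.1. Reduction to finite dimensions

Let $K$ and $K'$ be the odd and even kernels of $\mathcal H_{t_*}$. The space $K'$ is nonzero, since it contains the scaling of the metric. We eliminate it by allowing the prescribed tensor to move in finitely many even directions.

The map $s_{t_*}$ is injective on $K'$. For if $\zeta\in K'$ and $s_{t_*}(\zeta)=0$, then $w_{t_*}(\zeta)=0$ by (3.5), and then $\zeta=0$ by (3.4). Let

$$U=\bigl\{\,\overline{s_{t_*}(\zeta)}:\zeta\in K'\,\bigr\}.$$

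This is a finite dimensional space of smooth even tensors. For $\mu\in U$ define

$$G_t(\zeta,\mu)=F_{k_t+\mu}(h_t+\gamma,\varphi_\xi)-\int\operatorname{tr}_{h_t}\mu\;dV_{h_t}+\tfrac12\int|w_t(\zeta)|^2\,dV_{h_t}.\tag{4.2}$$

The origin is a critical point for every $t$, with Hessian

$$H_t(\zeta)-2\int\bigl\langle\mu,\overline{s_t(\zeta)}\bigr\rangle\,dV_{h_t}.\tag{4.3}$$

The second term involves only the even part of $\zeta$.

**Lemma 4.4.** *At $t=t_*$ the kernel of (4.3) is $K$.*

*Proof.* Let $(\zeta,\mu)$ lie in the kernel. Pairing with $K'$ shows that $\mu$ is orthogonal to $U$, so $\mu=0$. It follows that $\zeta\in K\oplus K'$. Pairing with $U$ shows that $s_{t_*}$ annihilates the even part of $\zeta$, which therefore vanishes. Conversely, $K$ lies in the kernel by parity. ∎

**Proposition 4.5.** *There are parameters $t$ near $t_*$ and smooth critical points $(\zeta,\mu)$ of $G_t$, arbitrarily small in $C^{2,\alpha}\oplus U$, such that $\zeta$ is not even.*

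*Proof.* Fix $\alpha\in(0,1)$ and an inner product on $U$. Up to a divergence, the integrand of (4.2) is a smooth function of $t$, $\mu$ and the 1-jet of $\zeta$. So the $L^2$ gradient of $G_t$ is a smooth map

$$\mathcal E_t:C^{2,\alpha}\oplus U\longrightarrow C^{0,\alpha}\oplus U,$$

defined near the origin. Its derivative at the origin is formally self-adjoint, and differs from the elliptic operator $\mathcal H_t\oplus0$ by an operator of finite rank. By Lemma 4.4, at $t=t_*$ this derivative maps the complement $K^\perp$ in the domain isomorphically onto the complement $K^\perp$ in the target.

The implicit function theorem gives, for $t$ near $t_*$ and small $v\in K$, a unique small $q_t(v)\in K^\perp$ with $\mathcal E_t(v+q_t(v))\in K$. It depends smoothly on $(t,v)$, and $q_t(0)=0$. Put

$$f_t(v)=G_t\bigl(v+q_t(v)\bigr).$$

Critical points of $f_t$ give critical points of $G_t$, and $0$ is a critical point of every $f_t$.

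Let $q_t'$ be the derivative of $q_t$ at $0$. Since $\mathcal V^1_{\rm odd}$ is an orthogonal summand for (4.3), the map $q'_t$ takes values in $\mathcal V^1_{\rm odd}\cap K^\perp$. By the equation defining $q_t$, the decomposition

$$\mathcal V^1_{\rm odd}=\{v+q_t'v:v\in K\}\ \oplus\ \bigl(\mathcal V^1_{\rm odd}\cap K^\perp\bigr)$$

is $H_t$-orthogonal. On the first summand $H_t$ is the Hessian of $f_t$ at $0$. On the second it is nondegenerate, of constant finite index, for $t$ near $t_*$. By Corollary 3.9 the Hessians of $f_t$ on the two sides of $t_*$ are therefore nondegenerate with different indices.

Theorem 4.1 supplies arbitrarily small critical points $v\ne0$. The corresponding $\zeta$ has the nonzero component $v$ in $K$, so it is not even. It is a $C^{2,\alpha}$ solution of a quasilinear system with smooth coefficients, which is elliptic because $\zeta$ is small. Hence it is smooth. ∎

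### §4.2. Removing the gauge

Fix a critical point as in Proposition 4.5, with $\delta=\|\zeta\|_{C^{2,\alpha}}$ sufficiently small. Put

$$\hat g=h_t+\gamma,\qquad\varphi=\varphi_\xi,\qquad g=\varphi_*\hat g.$$

The constants below are uniform in $t$.

**Lemma 4.6.** *We have $w_t(\zeta)=0$ and $\operatorname{Ric}_g=k_t+\mu$.*

*Proof.* Let $\Phi_r$ be the flow of a smooth vector field $\eta$. The first two terms of (4.2) are constant along the curve $(\Phi_r^*\hat g,\ \varphi\circ\Phi_r)$. In the variable $\zeta$ this curve has velocity $(L_\eta\hat g,J\eta)$, where $J$ is a bundle endomorphism with $\|J-1\|_{C^{1,\alpha}}=O(\delta)$. Since $(\zeta,\mu)$ is critical,

$$\int\bigl\langle w_t(\zeta),\ w_t(L_\eta\hat g,J\eta)\bigr\rangle\,dV_{h_t}=0.$$

By approximation in $C^2$ this holds for all $\eta\in C^{2,\alpha}$. The operator $\eta\mapsto w_t(L_\eta\hat g,J\eta)$ from $C^{2,\alpha}$ to $C^{0,\alpha}$ is within $O(\delta)$ of the isomorphism (3.4), so it is onto. Hence $w_t(\zeta)=0$.

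The last term of (4.2) now has zero derivative. By (3.2) we conclude that $\operatorname{Ric}_{\hat g}=\varphi^*(k_t+\mu)$. ∎

Thus $\operatorname{Ric}_g$ is even. It remains to see that the odd part of $\zeta$ is not an artifact of the gauge.

**Lemma 4.7.** *The metric $g$ is not even.*

*Proof.* Suppose that $\tau^*g=g$. The pair $\tilde\zeta=\tau^*\zeta$ also satisfies $w_t(\tilde\zeta)=0$. Its diffeomorphism is $\tilde\varphi=\tau\varphi\tau$, and its metric is $\tau^*\hat g=\tilde\varphi^*g$.

Write $\varphi^{-1}\tilde\varphi=\varphi_\eta$, so that $\|\eta\|_{C^1}=O(\delta)$. Then $\tilde\varphi=\varphi\circ\varphi_\eta$ and $\tau^*\hat g=\varphi_\eta^*\hat g$. Taylor's theorem gives, pointwise,

$$\tilde\zeta-\zeta=(L_\eta h_t,\eta)+O\bigl(\delta(|\eta|+|\nabla\eta|)\bigr).$$

Apply the linear operator $w_t$, pair with $\eta$, and integrate the divergence in (3.3) by parts. By (3.4),

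$$\int\bigl(|\nabla\eta|^2+k_t(\eta,\eta)\bigr)\le C\delta\int\bigl(|\nabla\eta|^2+|\eta|^2\bigr).$$

Since $k_t$ is positive definite, $\eta=0$ when $\delta$ is small. Then $\tilde\zeta=\zeta$, contrary to Proposition 4.5. ∎

*Proof of Theorem 3.10.* Take $\mathcal C=\mathcal C_{\rm sec}$ if $n=4$ and $\mathcal C=\mathcal C_{\rm op}$ if $n\ge5$. For small $\delta$ the metric $\hat g$ has curvature in $\mathcal C$, since $h_t$ does. So does the isometric metric $g$. Moreover $g$ is $C^1$-close to $h_t$, and hence to $h_0$. Lemmas 4.6 and 4.7 give

$$\operatorname{Ric}_{\tau^*g}=\tau^*\operatorname{Ric}_g=\operatorname{Ric}_g,\qquad\tau^*g\ne g.$$

The two metrics have the same volume, so they are not proportional. If they had the same Levi-Civita connection, then $\tau^*g$ would be parallel for $g$. A metric of positive sectional curvature has irreducible holonomy, so $\tau^*g$ would be a constant multiple of $g$, which we have just excluded. ∎
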